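\documentclass{amsart}
\usepackage{amssymb}

\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\coker}{coker}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}

\title{Exotic Spheres in All Large Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the cokernel of $J$ in the $n$-stem has order at least $\exp(cn^{1/5})$ for every sufficiently large $n$. Hence only finitely many stable stems vanish, and only finitely many spheres have a unique smooth structure. At each large prime $p$ we construct a five-parameter family of homotopy classes which fills a positive proportion of the stems below $p^5$, and we detect it in a filtered piece of the cobar complex of a small Hopf algebroid. An equidistribution theorem for primes shows that every large stem is reached.
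\end{abstract}

\maketitle

\section{Introduction}\label{sec:Intro}
We prove that every sphere of sufficiently large dimension has an exotic smooth structure. In dimension $n$, the structures come from $p$-torsion in the stable stems at primes $p$ of size about $n^{1/5}$. They are detected by means of the Hopf algebroid
\begin{equation}\label{eqn:Def}
(A,\Gamma)=\Big(\F_p[v_1,v_2^{\pm1},v_3,v_4]/(v_1^p),\ A[t_1,t_2,t_3,t_4]/(t_1^{p^2},t_2^{p^2},t_3^p)\Big),
\end{equation}
whose structure maps are inherited from $BP_*BP$.

For $n\geq5$, the oriented smooth structures on $S^n$ form a finite group $\Theta_n$. Those bounding parallelizable manifolds form a subgroup $bP_{n+1}$, and Kervaire and Milnor embed $\Theta_n/bP_{n+1}$ with index at most $2$ in $\coker J_n$, the cokernel of $J\colon\pi_nO\to\pi_n^s$ \cite{KM}. By their work and that of Browder, Hill-Hopkins-Ravenel, and Wang-Xu, the odd dimensional spheres with a unique smooth structure are $S^1$, $S^3$, $S^5$, and $S^{61}$ \cite{Browder,HHR,WangXu}. Wang and Xu conjecture that the complete list above dimension $4$ is $S^5$, $S^6$, $S^{12}$, $S^{56}$, and $S^{61}$.

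In even dimensions $bP_{n+1}$ is zero, so one has to find an element of $\coker J$ in a prescribed stem. Behrens, Hill, Hopkins, and Mahowald settled the even dimensions below $140$, and they reached more than half of all even dimensions using periodic families, many of them detected by $tmf$ \cite{BHHM}. Further periodic families are constructed in \cite{BBQ,CD}. As far as we know, it was open whether the exceptional dimensions even have density zero. Other questions about the size of the stems are discussed in \cite{Burklund}.

At larger primes, the intended substitute for $tmf$ is a connective form $eo_{p-1}$ of the higher real $K$-theory $EO_{p-1}$. Assuming its existence, Hill computed the homotopy of $eo_4$ by running Bockstein spectral sequences for a small Hopf algebroid and then applying the Toda differential \cite{Hill}. We take that computation as our model, but we work on the sphere itself and change the Hopf algebroid. The higher cohomology of (\ref{eqn:Def}), suitably truncated, has $v_1$-towers of length comparable to $p$, and these let us fill a positive proportion of the stems.

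\subsection{Organization}
In \S\ref{sec:Main}, we prove the arithmetic lemma which selects the prime, and we give the main results. Section~\ref{sec:Prelim} collects estimates for the Adams-Novikov $E_2$-term. In \S\ref{sec:Symbol}, we use (\ref{eqn:Def}) to define a multiplicative invariant of $\Ext$ classes. In \S\ref{sec:Diff}, we establish a Toda differential and use it to produce a permanent cycle on which the invariant is non-zero. The family is assembled in \S\ref{sec:Family}, and \S\ref{sec:EO} compares it with the homotopy of $EO_{p-1}$.

\section{Arithmetic Computations and Main Results}\label{sec:Main}

\subsection{Arithmetic Information}
Let $\mathcal U$ be a non-empty open subset of $\R^4\times\R_{>0}$. We call a prime $p$ \emph{admissible} for an integer $N$ if there are integers $a_j$ with
\[
N=a_0+a_1p+\dots+a_4p^4,\qquad (a_0/p,\dots,a_4/p)\in\mathcal U.
\]
Varying the prime in order to control the digits of a fixed integer is a familiar device in the study of binomial coefficients \cite{GR}. We will use the following theorem of Matom\"aki and Shao \cite{MS}, in which $\Lambda$ is the von Mangoldt function and $\|\cdot\|$ is the distance to the nearest integer. Fix $d$, let $H=P^{3/4}$, and let $g(x)=\sum_{j=1}^d\alpha_j(x-P)^j$. If
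\[
\Big|\sum_{P<n\leq P+H}\Lambda(n)e^{2\pi ig(n)}\Big|\geq H/(\log P)^2,
\]
then there is a positive integer $r\leq(\log P)^{O(1)}$ such that $\|r\alpha_j\|\leq(\log P)^{O(1)}H^{-j}$ for all $j$.

\begin{lem}\label{lem:Digits}
There is a $c>0$, depending only on $\mathcal U$, such that for all large $N$, the product of the admissible primes $p\geq cN^{1/5}$ is at least $\exp(cN^{1/5})$.
\end{lem}

\begin{proof}
Fix $(u_0,\dots,u_4)\in\mathcal U$ and a small $\eta>0$. Put $P_0=(N/u_4)^{1/5}$ and $I=(P_0,(1+\eta)P_0]$. We claim that the points $(N/p,\dots,N/p^4)$ for $p\in I$, weighted by $\log p$, become equidistributed in $(\R/\Z)^4$ as $N\to\infty$.

Let $F(x)=N\sum_{j=1}^4h_jx^{-j}$ for fixed integers $h_j$, not all zero, and let $m$ be least with $h_m\neq0$. Up to a negligible remainder, divide $I$ into intervals $(P,P+P^{3/4}]$. On each, $F$ differs from its Taylor polynomial of degree $16$ by $O(P^{-1/4})$. The Taylor coefficient $\alpha_{6-m}$ has size comparable to $1/P$. Since $6-m\geq2$ and $H^{-2}=P^{-3/2}$, no $r$ as above exists. Thus $\sum_{n\in I}\Lambda(n)e^{2\pi iF(n)}=o(P_0)$, and Weyl's criterion gives the claim.

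By the prime number theorem, $\sum\log p$ is therefore at least a constant times $P_0$ when taken over those $p\in I$ for which there are integers $N_j$ with
\[
|N/p^j-N_j-u_{j-1}|<\eta\qquad(1\leq j\leq4).
\]
For such a prime, put $N_0=N$, $a_j=N_j-pN_{j+1}$ for $j<4$, and $a_4=N_4$. Then $N=\sum a_jp^j$ and $a_j/p=u_j+O(\eta+1/p)$, so $p$ is admissible.
\end{proof}

\subsection{Main Results}
The rest of the paper proves the following statement.

\begin{thm}\label{thm:Local}
There is a non-empty open set $\mathcal U\subset\R^4\times\R_{>0}$ with the following property. If $p$ is a sufficiently large prime which is admissible for $N$, then the $p$-local Adams-Novikov $E_\infty$-term of the sphere is non-zero above the $1$-line in both of the stems $2N-1$ and $2N$.
\end{thm}

At an odd prime, every non-zero element of the image of $J$ is detected on the $1$-line \cite[Chapter 5]{GreenBook}. So $p$ divides the order of $\coker J$ in these two stems, and Lemma~\ref{lem:Digits} gives our main theorem.

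\begin{thm}\label{thm:Main}
There is a $c>0$ such that, for every sufficiently large $n$, the odd part of $\coker J_n$ has order at least $\exp(cn^{1/5})$. In particular, $\pi_n^s=0$ for only finitely many $n\geq0$.
\end{thm}

\begin{cor}
For every sufficiently large $n$, we have $|\Theta_n/bP_{n+1}|\geq\exp(cn^{1/5})$. Only finitely many spheres have a unique smooth structure.
\end{cor}

We give no numerical value for ``sufficiently large,'' so the exact list conjectured by Wang and Xu is not proved here.

\section{Preliminary Remarks on the $E_2$-term}\label{sec:Prelim}

\subsection{Notation}
From now on $p$ is larger than a suitable absolute constant. We put
\[
q=2p-2,\qquad k=(p+1)^2,\qquad \ell=\lfloor2^{-18}p\rfloor,\qquad L=\lfloor\ell/10\rfloor,
\]
and $\doteq$ denotes equality up to a unit of $\F_p$. Let $R_j=BP_*/(p,v_1^j)$ and $R_\infty=BP_*/p$. These are realized by the cofiber $M_j$ of the $j$th power of the Adams self-map and by $M_\infty=V(0)$.

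We work in Hovey's stable category of $BP_*BP$-comodules \cite{Hovey}, in which $R_j$ is a commutative algebra, and we write $X/a$ for the cofiber of multiplication by a cohomology class $a$. Put $H^{s,w}(X)=\Ext^{s,qw}(BP_*,X)$. We call $w$ the \emph{weight}, so that the stem is $qw-s$. The \emph{residue} is the weight modulo $p+1$. Thus $v_i$ and $t_i$ have weight $(p^i-1)/(p-1)$. Their residue is $1$ for $i$ odd and $0$ for $i$ even, and taking $p$th powers changes the sign of the residue.

In the cobar complex, put
\[
h_{ij}=t_i^{p^j},\qquad b_{ij}=C_p(h_{ij}|1,\,1|h_{ij}),\qquad C_p(x,y)=\tfrac1p\big((x+y)^p-x^p-y^p\big).
\]
We use Hazewinkel's generators and the following formulas \cite[\S4.3]{GreenBook}:
\begin{align*}
dv_2&=v_1t_1^p-v_1^pt_1,& dt_2&=v_1b_{10}-t_1|t_1^p&&\bmod p,\\
dv_3&=v_2t_1^{p^2}-v_2^pt_1,& dt_3&=v_2b_{11}-t_1|t_2^p-t_2|t_1^{p^2}&&\bmod(p,v_1),\\
dv_3&=v_1t_2^p-v_1^{p^2}t_2,& dt_3&=v_1b_{20}&&\bmod(p,t_1),\\
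dv_4&=v_2t_2^{p^2}-v_2^{p^2}t_2,& dt_4&=v_2b_{21}-t_2|t_2^{p^2}&&\bmod(p,v_1,t_1).
\end{align*}
Modulo $t_1$ alone, $v_1$ is invariant, $t_2$ is primitive, and $dv_2=pt_2$.

The formulas show that
\[
z=v_2^pt_2+v_2(t_2^p-t_1^{p^2+p})-v_3t_1^p
\]
defines a class in $H^{1,k}(R_1)$. It is the class $v_2^{p+1}\zeta_2$ of Miller, Ravenel, and Wilson \cite{MRW}. Its $p$th power in the ring $BP_*BP$ is a $1$-cocycle modulo $(p,v_1^p)$. Since $(p^2,v_1^p)$ is invariant, this cocycle has a mod $p$ Bockstein
\[
C\in H^{2,pk}(R_p).
\]

\subsection{Reduction to Smaller Hopf Algebroids}
We need three quotients of the Hopf algebroid $\bar\Gamma=BP_*BP/(p,v_1)$ over $R_1$:
\[
R_1,\qquad\Sigma_0=R_1[t_2]/(t_2^p),\qquad\Sigma_1=\bar\Gamma/(t_1^{p^2},t_2^p).
\]
The next lemma is a form of Ravenel's method of descent \cite[Chapter 7]{GreenBook}.

\begin{lem}\label{lem:Descent}
Let $\Sigma$ be one of these quotients, and let $X$ be a finite cell $R_1$-module. In any bounded range of weights, $H^{**}(X)$ has a finite $H^{**}(R_1)$-linear filtration whose layers are subquotients of the modules $m\cdot H^{**}(\Sigma;X)$. Here $m$ runs over the monomials in exterior generators $h_{ij}$ and polynomial generators $b_{ij}$, for those $(i,j)$ with $t_i^{p^j}=0$ in $\Sigma$.

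If $\Sigma$ is $R_1$ or $\Sigma_0$, then the same modules, with the monomials involving $b_{10}$ omitted, bound $H^{**}(X/b_{10})$ in this sense. For $H^{**}(X/(b_{10},b_{11}))$, we may also omit those involving $b_{11}$.
\end{lem}

\begin{proof}
Pass from $\bar\Gamma$ to $\Sigma$ by killing the relevant $t_1^{p^j}$ in order of decreasing $j$, then the $t_2^{p^j}$, and so on. In each case start with a $j$ so large that the weights in question are unaffected. Every element is primitive when it is killed. This needs comment only for $\Sigma_0$ and $i\geq3$. There it follows from $\sum^F\Delta t_i=\sum^Ft_i|t_j^{p^i}$, because the non-linear terms of the formal group law over $R_1$ have degree at least $p^2$, and so the formal sum of $t_2|1$ and $1|t_2$ is their ordinary sum once $t_2^p=0$.

At a typical step, $x=t_i^{p^j}$ is primitive and $x^p=0$. By change of rings, cohomology over the quotient by $x$ is cohomology with coefficients in $X\otimes\F_p[x]/x^p$. The exact sequence
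\begin{equation}\label{eqn:Periodic}
0\to\F_p\to\F_p[x]/x^p\xrightarrow{\ d/dx\ }\F_p[x]/x^p\to\F_p\to0
\end{equation}
represents a unit multiple of $b_{ij}$. Splicing copies of it gives a resolution with terms indexed by the $h_{ij}^\epsilon b_{ij}^n$, and the cofiber of $b_{ij}$ is built from the first two terms. Now combine the resulting filtrations.
\end{proof}

\begin{cor}\label{cor:Bounds}
Let $1\leq j\leq\infty$.
\begin{enumerate}
\item $H^{s,w}(R_j)=0$ if $w<p(s-1)/2$, and $H^{s,w}(R_j/b_{10})=0$ if $w<p^2(s-3)/2$.
\item In weights less than $p$, $H^{**}(R_1)$ is spanned by $1$ and $h_{10}$.
\item If $j\leq p/2$, then $H^{**}(R_j/b_{10})$ vanishes in weight $2k-2$.
\item $(v_2b_{11})^4=0$ in $H^{**}(R_1)$.
\item $v_1^2b_{10}=0$ in $H^{**}(R_j)$.
\end{enumerate}
\end{cor}

\begin{proof}
For (1) through (3), filter by powers of $v_1$ and take $\Sigma=R_1$. Among the $h_{ij}$ and $b_{ij}$, only $h_{10}$ has weight less than $p$, and only $h_{10}$, $h_{11}$, $h_{20}$, and $b_{10}$ have weight less than $p^2$. This gives (1) and (2).

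In (3), a monomial has at most two factors from $v_3$, $h_{12}$, $h_{21}$, $h_{30}$, $b_{11}$, and $b_{20}$, each of residue $0$ or $1$. Its residue therefore lies in $[-1,j+2]$, while $2k-2$ has residue $-2$.

For (4), the formula for $dt_3$ shows that $v_2b_{11}$ restricts to zero over $\Sigma_1$. In weights less than $p^3$, the filtration for $\Sigma_1$ has four layers, indexed by the exterior algebra on $h_{12}$ and $h_{21}$.

Finally, $v_1^2b_{10}=v_1h_{10}h_{11}=v_1^ph_{10}^2=0$.
\end{proof}

\section{Computation of Leading Terms}\label{sec:Symbol}

\subsection{A Filtered Cobar Complex}
Raising the formulas for $dt_2$ and $dt_3$ modulo $(p,v_1)$ to the $p$th power shows that the relations in (\ref{eqn:Def}) are compatible with the coproduct. Since $v_2^p$ is invariant modulo $(p,v_1^p)$, we may invert $v_2$. Let $\Omega$ be the unnormalized cobar complex of $(A,\Gamma)$, with coefficients written on the left.

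Define the \emph{size} of a monomial by counting $1$ for each factor $v_3$ and $p$ for each factor $v_4$ or $t_4$. For weight reasons, the right unit and coproduct do not increase size. The monomials of size less than $lp$ therefore span a subcomplex $\Omega_l$, free over $\F_p[v_1]/v_1^p$, and $\Omega_l\Omega_{l'}\subset\Omega_{l+l'}$. For $j,l\leq p$, the cobar complex of $R_j$ maps to $\Omega_l/v_1^j$ in weights less than $lp^3$. Put $K=\F_p[v_2^{\pm1}]$.

The $E_1$-term of the $v_1$-Bockstein spectral sequence for $\Omega_l$ has a wide gap.

\begin{prop}\label{prop:Gap}
If $l\leq L$, $s\leq L$, and the residue of $w$ lies in $[1,p-3L]$, then $H^{s,w}(\Omega_l/v_1)=0$.
\end{prop}

\begin{proof}
Let $G$ be the Hopf algebra $K[t_1,t_2,t_3]/(t_1^{p^2},t_2^{p^2},t_3^p)$. It coacts on $K[v_3]$ by $v_3\mapsto v_3-v_2^pt_1$. Let $X_n$ be the subcomodule spanned by the $v_3^i$ with $i<np$.

Filter $\Omega_l/v_1$ by total degree in $v_4$ and $t_4$. The associated graded is a sum of tensor products of cosimplicial modules. In each, one factor involves only $v_4$ and $t_4$, and so has residue $0$, and the other is the cobar complex of $G$ with coefficients in some $X_n$ with $n\leq l$. In turn, $X_n$ is filtered with quotients $v_3^{pi}X_1$ for $i<n$, and $v_3^{pi}$ has residue $-i$.

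We claim that the residues occurring in $H^s(G;X_1)$ lie in $[-s-5,0]$. Over $G$ we have $v_2b_{11}=h_{10}h_{21}$, so $b_{11}^2=0$. Hence $H^{s,w}(G;X_1)$ is a summand of $H^{s+3,w+2p^2}(G;X_1/b_{11}^2)$. By (\ref{eqn:Periodic}), the object $X_1/b_{11}^2$ is built from four copies of
\[
X_1\otimes\F_p[t_1^p]/t_1^{p^2}\cong K[t_1]/t_1^{p^2},
\]
indexed by $1$, $h_{11}$, $b_{11}$, and $b_{11}h_{11}$. By change of rings, each copy has cohomology
\[
K[b_{20},b_{21},b_{30}]\otimes E(h_{20},h_{21},h_{30}).
\]
Of all these generators, $b_{11}$ and $h_{30}$ have residue $1$, while $h_{11}$ and $b_{30}$ have residue $-1$, and the rest have residue $0$. So the residue of $w+2p^2$ lies in $[-s-3,2]$. Since $2p^2$ has residue $2$, this proves the claim.

The residues in $H^s(\Omega_l/v_1)$ thus lie in $[-l-s-4,0]\subset[-3L,0]$. Modulo $p+1$, this interval is disjoint from $[1,p-3L]$.
\end{proof}

At the edge of the gap, classes can be detected by restriction. Let $\Xi_l$ be the quotient complex of $\Omega_l$ obtained by setting $v_1$, $v_3$, $t_1$, and $t_3$ equal to zero, and let
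\[
S=K[b_{20}]\otimes E(h_{21}).
\]

\begin{prop}\label{prop:Target}
For $2\leq l<p$, the map $S\to H^*(\Xi_l)$ is injective, and its image contains the image of $H^*(\Xi_{l-1})$.
\end{prop}

\begin{proof}
Filter by degree in $v_4$ and $t_4$. The $E_1$-term is the part of
\[
K[v_4,b_{20},b_{21}]\otimes E(h_{20},h_{21},h_{40})
\]
of degree less than $l$ in $v_4$ and $h_{40}$. We have $d_1v_4=-v_2^{p^2}h_{20}$ and $d_1h_{40}=v_2b_{21}$. So $E_2$ is $S$ in degree $0$ and is zero in degrees $1$ through $l-2$. The same holds for $\Xi_{l+1}$ through degree $l-1$, and comparison with $\Xi_{l+1}$ rules out a differential from degree $l-1$ to $S$. The image of $H^*(\Xi_{l-1})$ has filtration at most $l-2$, so it lies in $S$.
\end{proof}

\subsection{The Symbol}
Let $a\in H^{s,w}(R_j)$, and let $e\in[0,p]$ be the residue of $w$. We say that $a$ is \emph{in range} if
\begin{equation}\label{eqn:Range}
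s\leq L,\qquad w<Lp^3/2,\qquad e<j,\qquad e\leq p-3L.
\end{equation}
Choose $l$ with $w/p^3<l<L$. Proposition~\ref{prop:Gap} shows that $\Omega_l/v_1^e$ has no cohomology in weight $w$ and degree at most $L$. Hence
\[
v_1^e\colon H^{s,w-e}(\Omega_l/v_1)\longrightarrow H^{s,w}(\Omega_l/v_1^{e+1})
\]
is an isomorphism. The image of $a$ on the right determines a class on the left, and we define the \emph{symbol} $\sigma(a)\in S$ to be the image of that class in $H^*(\Xi_L)$. It is linear in $a$, independent of $l$, and compatible with reduction in $j$.

\begin{prop}\label{prop:Mult}
If $a$ and $a'$ are in range, and $s+s'$, $w+w'$, and $e+e'$ satisfy (\ref{eqn:Range}), then $\sigma(aa')=\sigma(a)\sigma(a')$.
\end{prop}

\begin{proof}
Take $l$ and $l'$ minimal. The images of $a$ and $a'$ modulo $v_1^{e+e'+1}$ are represented by $v_1^eu$ and $v_1^{e'}u'$, where $u\in\Omega_l$ and $u'\in\Omega_{l'}$ are cocycles modulo $v_1$. The product is represented by $v_1^{e+e'}uu'$. By Proposition~\ref{prop:Target}, $u$ and $u'$ are cohomologous to $\sigma(a)$ and $\sigma(a')$ in $\Xi_{l+1}$ and $\Xi_{l'+1}$. We can multiply these relations because $l+l'+2\leq L$.
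\end{proof}

In particular, such a product has symbol zero if $s$ and $s'$ are both odd.

\begin{prop}\label{prop:Values}
We have $\sigma(v_1)=1$, $\sigma(v_2^p)=v_2^p$, and
\[
\sigma(h_{10})\doteq v_2^{-p}h_{21},\qquad\sigma(b_{11})\doteq v_2^{-1}b_{20},\qquad\sigma(C)\doteq v_2^{p^2}b_{20}.
\]
\end{prop}

\begin{proof}
The first two values are immediate. By the formulas modulo $(p,v_1)$, the cocycles
\[
t_1+d(v_2^{-p}v_3)\qquad\text{and}\qquad b_{11}-d(v_2^{-1}t_3-v_2^{-p-1}v_3t_2^p)
\]
are divisible by $v_1$ in $\Omega_1$. By the formulas modulo $(p,t_1)$, setting $t_1=0$ turns them into
\[
v_1v_2^{-p}t_2^p\qquad\text{and}\qquad-v_1\big(v_2^{-1}b_{20}-v_2^{-p-1}t_2^p|t_2^p\big).
\]
Since $h_{21}^2=0$, this gives the next two values.

The class $C$ has residue $0$. Its image in $\Xi_1$ is $-C_p(z|1,1|z)$, where now $z=v_2^pt_2+v_2t_2^p$. The group $H^2(\Xi_1)$ is spanned over $K$ by $b_{20}$, $b_{21}$, and $h_{20}h_{21}$, and the last two die in $\Xi_2$. Setting $t_2^p=0$ shows that the coefficient of $b_{20}$ is $-v_2^{p^2}$.
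\end{proof}

\section{Adams-Novikov Differentials}\label{sec:Diff}
We do not claim that $C$ survives. We will show that a multiple of $C$ survives after adding a product of two odd classes, a change which the symbol does not see. By a permanent cycle we mean a class which supports no differential.

\subsection{Interlude: Synthetic Spectra}
We use Pstr\k{a}gowski's category of $BP$-synthetic spectra \cite{Pstragowski}; see also \cite[\S9]{BHS}. It is a presentably symmetric monoidal stable $\infty$-category with unit $\mathbf 1$, a lax symmetric monoidal functor $\nu$ from $p$-local spectra, and a self-map $\tau$ of $\mathbf 1$. Inverting $\tau$ and reducing modulo $\tau$ are colimit-preserving symmetric monoidal functors, to spectra and to the stable category of comodules respectively. They send $\nu X$ to $X$ and to $BP_*X$. The functor $\nu$ preserves cofiber sequences which are short exact in $BP$-homology, and the $\tau$-Bockstein spectral sequence of $\nu X$ is the Adams-Novikov spectral sequence of $X$, up to sign.

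Put $T=\tau^q$ and $H^{s,w}(X)=H^{s,w}(X/\tau)$. All our objects have cohomology only in integral weights. Indexing spheres $S^{s,w}$ and homotopy groups $\pi^{s,w}$ in the same way as cohomology, we therefore have $\pi^{s,w}(X/T)=H^{s,w}(X)$ and a long exact sequence
\[
\cdots\xrightarrow{\ T\ }\pi^{s,w}X\to H^{s,w}(X)\xrightarrow{\ \partial\ }\pi^{s+q+1,w+1}X\xrightarrow{\ T\ }\cdots.
\]
The reduction of $\partial a$ is $d_{2p-1}a$, and $a$ is a permanent cycle if $\partial a$ is divisible by every power of $T$. Exactness also gives the following.

\begin{lem}\label{lem:Torsion}
If a non-zero $a\in\pi^{s,w}X$ vanishes when $\tau$ is inverted, then $T^{r-1}a=\partial\xi\neq0$ for some $r\geq1$ and some $\xi\in H^{s-1-rq,w-r}(X)$.
\end{lem}

\subsection{Classes of Small Weight}
The spectrum $M_\ell$ has a unital multiplication. Indeed, the obstructions lie in $\pi_iM_\ell$ with $i\leq2\ell q+3$ and $i\equiv1,2,3$ modulo $q$, and these groups vanish by Corollary~\ref{cor:Bounds}. So the Adams-Novikov spectral sequences of $M_\ell$ and $M_\infty$ are multiplicative.

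\begin{lem}\label{lem:Small}
Let $j$ be $\ell$ or $\infty$, and let $a\in H^{s,w}(R_j)$. Suppose either that $w\leq0.9p^3$, or that $w\leq1.9p^3$ and $d_{2p-1}a=0$. Then $v_1^2a$ is a permanent cycle.
\end{lem}

\begin{proof}
Let $\beta_1\in\pi^{2,p}\mathbf 1$ lift $b_{10}$. By parts (1) and (5) of Corollary~\ref{cor:Bounds}, $v_1^2\beta_1$ is zero in $\pi_*V(0)$. By Lemma~\ref{lem:Torsion}, it is also zero in $\pi^{**}\nu V(0)$. Multiplication by $v_1^2$ on $\nu M_j$ therefore factors through $\nu M_j/\beta_1$.

In that object, the obstructions to dividing $\partial a$ by powers of $T$ lie in $H^{s+1+rq,w+r}(R_j/b_{10})$ for $r\geq1$, and the first is the image of $d_{2p-1}a$. By Corollary~\ref{cor:Bounds}(1), these groups vanish for $r\geq1$ in the first case and for $r\geq2$ in the second.
\end{proof}

\subsection{A Toda Differential}
Write $D_pX=(X^{\otimes p})_{h\Sigma_p}$. The input from topology is a mod $p$ form of Toda's relation \cite{Toda}.

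\begin{lem}\label{lem:Toda}
If $c$ is the bottom cell of $\Sigma^{2m}V(0)$, then $v_1c^p=0$ in the homotopy of $D_p(\Sigma^{2m}V(0))\wedge V(0)$.
\end{lem}

\begin{proof}
Let $u$ be the homology class with $\beta u=c$. The Nishida relations \cite[Theorem I.1.1]{CLM} give $P^1_*Q^{m+1}u=0$ and $P^1_*\beta Q^{m+1}u\doteq c^p$. In the Atiyah-Hirzebruch spectral sequence for $V(0)$-homology, the first possible differential on $Q^{m+1}u$ is $\alpha_1$ times $P^1_*$, so it is zero. Comparison with $k(1)$ shows that the next is $v_1$ times the Milnor operation $Q_1$. It hits a unit multiple of $v_1c^p$.
\end{proof}

\begin{prop}\label{prop:Toda}
There are classes $\xi\in H^{1,pk}(R_\ell)$ and $\Pi\in H^{2p,pk}(R_\ell/b_{10})$ such that
\begin{enumerate}
\item the image of $d_{2p-1}\xi$ in $H^{**}(R_\ell/b_{10})$ is $v_1\Pi$, and
\item the restriction of $\Pi$ to $H^{**}(\Sigma_0;R_1/b_{10})$ is a unit multiple of the image of $(v_2b_{20})^p$.
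\end{enumerate}
\end{prop}

\begin{proof}
We apply $D_p$ to the class $z$. Write $R=R_{\ell+1}$.

\emph{The universal example.} Let $W=S^{1,k}\otimes(\nu M_1)^\vee$. It has four cells, which we name as follows:
\[
u\colon(1,k),\qquad c\colon(2,k),\qquad y\colon(2,k-1),\qquad x\colon(3,k-1).
\]
There is a cofiber sequence $W_1\to W\to W_2$ of which the outer terms are Moore objects, $W_1$ on $x,y$ and $W_2$ on $c,u$. Regard $z$ as a map $S^{1,k}\to\nu M_1/T$. It is dual to a map $\widetilde W\to\mathbf 1$, where $\widetilde W=W\otimes(\mathbf 1/T)^\vee$, and this gives
\[
f\colon D_p\widetilde W\to\mathbf 1.
\]
Modulo $\tau$, the projection $\widetilde W\to W$ splits, so $\widetilde W=W\oplus W'$ with $W'=S^{2p-1,1}\otimes W$. The map $W\to BP_*$ on the first summand is dual to $z$. We denote it by $f$ too.

\emph{The cells.} Let $U=(D_pW/\tau)\otimes R$. It has a finite filtration with layers
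\[
D_jW_1\otimes D_{p-j}W_2\otimes R,\qquad 0\leq j\leq p,
\]
where layer $0$ is a quotient and layer $p$ a subobject. Modulo $\tau$, each $W_i$ is a shift of $BP_*$ tensored with a complex of abelian groups. Layer $j$ is therefore a free $R$-module on cells of weight $pk-j$, given by the usual basis for the mod $p$ homology of an extended power.

The cells are of two kinds. First, there are the graded commutative monomials of length $p$ in $u,c,y,x$. These have $2p-1\leq s\leq2p+1$. Second, in layers $0$ and $p$ there are Dyer-Lashof classes. Those on a generator of bidegree $(s,w)$ have weight $pw$, and their cohomological degree is less than $ps$ and congruent to $s$ or $s+1$ modulo $q$.

For the coefficients, note that $H^{0,p}(R)=H^{0,p}(R_1)=0$. By Corollary~\ref{cor:Bounds}, the cohomology of $R$ and of $R_1$ in weights at most $p+1$ has $s\leq3$.

\emph{The source.} Apply Lemmas~\ref{lem:Toda} and \ref{lem:Torsion} to $v_1c^p\in\pi^{2p,pk+1}(D_pW_2\otimes\nu V(0))$, which is non-zero modulo $\tau$. There is no cohomology in weights below $pk$, so $r=1$. We obtain a class of bidegree $(1,pk)$ whose $d_{2p-1}$ is $v_1c^p$.

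Its image in layer $0$ lifts to a class $\tilde\xi\in H^{1,pk}(U)$, because $H^{2,pk}$ vanishes on the other layers. Indeed, the only cells there with $s\leq2$ are in layer $p$. They have $s=2$ or $s\leq4-q$, and the corresponding coefficient groups in weight $p$ are zero.

Regard $\tilde\xi$ as a class for $D_p\widetilde W\otimes\nu M_{\ell+1}$. We claim that $d_{2p-1}\tilde\xi$, of bidegree $(2p,pk+1)$, lies in the summand $U$. In the summands $D_jW'\otimes D_{p-j}W$ with $0<j<p$, all cells have $s>2p$. The same is true of the monomials in $D_pW'$. The remaining cells of $D_pW'$ of weight at most $pk+1$ have weight $pk$ and degree congruent to $2p+1$, $2p+2$, or $2p+3$ modulo $q$. Coefficients of weight $1$ have $s\leq1$, so these do not contribute either. This proves the claim. By naturality, the image of $d_{2p-1}\tilde\xi$ in layer $0$ is $v_1c^p$. We let $\xi$ be the reduction of $f_*\tilde\xi$ to $R_\ell$.

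\emph{The target.} The cell $y$ is a cocycle in $W\otimes R$. Let $\bar U$ be the cofiber of the map $W\otimes R\to U$ given by multiplication by $y^{p-1}$. It has the cells of $U$ other than $y^{p-1}u$, $y^{p-1}c$, $y^p$, and $y^{p-1}x$. By Corollary~\ref{cor:Bounds}(3), $(f_*y)^2$ is zero in $H^{**}(R/b_{10})$. So $U\to R\to R/b_{10}$ extends to an $R$-linear map $\bar U\to R/b_{10}$.

Consider $H^{2p,pk+1}(\bar U\otimes_RR_1)$. Layer $j$ contributes through coefficients of weight $j+1$, so by Corollary~\ref{cor:Bounds}(2) only $j=0$, $p-1$, and $p$ can occur. A contribution from layer $p-1$ needs a cell with $s<2p$, and the only one was $y^{p-1}u$. A contribution from layer $p$ needs a cell with $2p-3\leq s\leq2p$, and the only one was $y^p$. So this group injects into the cohomology of layer $0$, where $v_1c^p$ reduces to zero.

The exact sequence $0\to R_\ell\xrightarrow{v_1}R\to R_1\to0$ now shows that the image of $d_{2p-1}\tilde\xi$ in $\bar U$ is $v_1\widetilde\Pi$, for some $\widetilde\Pi\in H^{2p,pk}(\bar U\otimes_RR_\ell)$. The image of $\widetilde\Pi$ in layer $0$ is $c^p$. Let $\Pi$ be its image in $R_\ell/b_{10}$. Then (1) holds.

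\emph{The restriction.} The cohomology $H^{**}(\Sigma_0;R_1)$ vanishes in weights $1$ through $p$. After restricting to $\Sigma_0$, the cell $c$ therefore lifts uniquely to a cocycle in $W\otimes R_1$, and a class of weight $pk$ in $\bar U\otimes_RR_1$ is determined by its image in layer $0$. So $\widetilde\Pi$ restricts to $c^p$, and $\Pi$ restricts to the image of $(f_*c)^p$.

To find $f_*c$, first restrict to $BP_*BP/(v_1,t_1)$. There $W_2$ splits off $W$, and $f_*c$ is, up to sign, the mod $p$ Bockstein of $z=v_2^pt_2+v_2t_2^p$. This Bockstein is $t_2|t_2^p-v_2b_{20}$, which gives (2).
\end{proof}

\subsection{Division by the Target}
Put $\kappa=2^{16}\ell$, so that $p/5\leq\kappa\leq p/4$.

\begin{prop}\label{prop:Divide}
Let $a\in H^{s,w}(R_\ell)$, where $s\geq2p+20$ and $w\leq1.5p^3$. Then
\[
v_1^3v_2^{\kappa p}a=(d_{2p-1}\xi)\,a'
\]
for some $a'\in H^{**}(R_\ell)$.
\end{prop}

\begin{proof}
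The $R_\ell$-module $Q=R_\ell/b_{10}$ has a unital multiplication, because $2$ is invertible and the map $Q\to\operatorname{Sym}^2Q$ is an equivalence. In particular, $b_{10}$ acts by zero on $Q$. Let $Z$ be the cofiber of multiplication by $\Pi$ on $Q$, and put $\bar Z=Z\otimes_{R_\ell}R_1$. All weights which occur below are less than $2p^3$.

Over $\Sigma_0$, Proposition~\ref{prop:Toda}(2) identifies $\bar Z$ with a sum of two copies of $R_1/(v_2b_{20})^p$, generated in degrees $s=0$ and $s=1$. Multiplication by $b_{20}$ on $H^s(\Sigma_0;R_1)$ is surjective for $s\geq0$ and injective for $s\geq1$. So $v_2^{2p}$ annihilates $H^s(\Sigma_0;\bar Z)$ for $s\geq2p+1$.

Apply Lemma~\ref{lem:Descent} to $\bar Z/(b_{10},b_{11})$ with $\Sigma=\Sigma_0$. A monomial of weight less than $2p^3$ is formed from nine exterior generators and at most one of $b_{12}$, $b_{21}$, and $b_{30}$. There are at most $2^{11}$ such monomials, and each has $s\leq11$. The object $\bar Z/(b_{10}^2,b_{11}^4)$ is built from eight copies of $\bar Z/(b_{10},b_{11})$, shifted by at most $8$ in $s$. Its cohomology in degrees $s\geq2p+20$ is therefore annihilated by $v_2^{2^{15}p}$.

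Now $b_{10}^2$ acts by zero on $\bar Z$, and $(v_2b_{11})^4=0$. So multiplication by $v_2^4$ on $\bar Z$ factors through $\bar Z/(b_{10}^2,b_{11}^4)$, and $v_2^{2^{16}p}$ annihilates $H^s(\bar Z)$ for $s\geq2p+20$. Since $Z$ is built from $\ell$ copies of $\bar Z$, the class $v_2^{\kappa p}a$ maps to zero in $H^{**}(Z)$.

Thus $v_2^{\kappa p}a=\Pi a''$ in $H^{**}(Q)$ for some $a''$, and so $v_1v_2^{\kappa p}a=(d_{2p-1}\xi)a''$ there. By Corollary~\ref{cor:Bounds}(5), there is an $R_\ell$-linear map $Q\to R_\ell$ sending $1$ to $v_1^2$. Apply it to this relation.
\end{proof}

\begin{thm}\label{thm:NewClass}
The group $H^{**}(R_\ell)$ contains a permanent cycle with the same bidegree and the same symbol as $v_1^9v_2^{p^2}b_{11}^{10}C$.
\end{thm}

\begin{proof}
Apply Proposition~\ref{prop:Divide} to $a=d_{2p-1}(b_{11}^{10}C)$, which has $s=2p+21$. The resulting class $a'$ has $s=21$ and weight $3+10p^2+\kappa p(p+1)$, so its residue is $13$. By Lemma~\ref{lem:Small}, both $v_1^2a'$ and $v_1^5v_2^{\kappa p}$ are permanent cycles. The Leibniz rule shows that $d_{2p-1}$ vanishes on
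\[
C'=v_1^5v_2^{\kappa p}b_{11}^{10}C-\xi\cdot v_1^2a'.
\]
This class has weight at most $1.9p^3$, so $v_1^2C'$ is a permanent cycle. So is $v_1^2v_2^{(p-\kappa)p}$, and we take their product. The classes $\xi$ and $v_1^2a'$ are in range and of odd degree, so the correction term has symbol zero.
\end{proof}

\section{The Family in the Homotopy of the Sphere}\label{sec:Family}

\subsection{Generators}
Table~\ref{Tab:Gen} lists five permanent cycles in $H^{**}(R_\ell)$. The classes $g_2$ and $g_4$ survive by Lemma~\ref{lem:Small}, and $g_3$ is the product of $v_1^2v_2^{\kappa p}$ and $v_1^2v_2^{(p-\kappa)p}$. The class $g_5$ is the one given by Theorem~\ref{thm:NewClass}. By Propositions~\ref{prop:Mult} and \ref{prop:Values}, the symbol of each is a unit of $K$ times a power of $b_{20}$.

\begin{table}[ht]
\begin{tabular}{llccl}
 & Class & $s$ & Residue & Half of the stem\\ \hline
$g_1$ & $v_1$ & $0$ & $1$ & $f_1=p-1$\\
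$g_2$ & $v_1^2v_2^p$ & $0$ & $2$ & $f_2=(p^3-p)+2f_1$\\
$g_3$ & $v_1^4v_2^{p^2}$ & $0$ & $4$ & $f_3=(p^4-p^2)+4f_1$\\
$g_4$ & $v_1^2b_{11}$ & $2$ & $3$ & $f_4=(p^3-p^2-1)+2f_1$\\
$g_5$ & $v_1^9v_2^{p^2}b_{11}^{10}C+\cdots$ & $22$ & $19$ & $f_5=f_2+2f_3+10f_4-21f_1-1$
\end{tabular}
\caption{Permanent Cycles for $M_\ell$}\label{Tab:Gen}
\end{table}

Put $f_0=(p-1)(2p^2+p+3)-2$.

\begin{prop}\label{prop:Family}
Let $m_1,\dots,m_5$ be integers in $[0,L/100]$, and let
\[
N'=f_0-\ell f_1+\sum_{i=1}^5m_if_i.
\]
Then the Adams-Novikov $E_\infty$-term of the sphere is non-zero above the $1$-line in the stems $2N'$ and $2N'+q-1$.
\end{prop}

\begin{proof}
Let $g=\prod g_i^{m_i}\in H^{s,w}(R_\ell)$. It is a permanent cycle with $s\leq L/4$, with $w\leq Lp^3/4$, and with residue $e\leq L/3$. Its symbol is a unit times $b_{20}^{s/2}$. Put $m=p+1+e-\ell$, and note that $m+5\leq p-3L$. We move $g$ to the sphere by two connecting homomorphisms. These preserve permanent cycles, by the geometric boundary theorem \cite[Theorem 2.3.4]{GreenBook}.

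Modulo $p$, we have $dv_2=v_1t$, where $t=t_1^p-v_1^{p-1}t_1$ is primitive. The cochain $\theta=v_1^{-1}C_p(v_2,v_1t)$ has weight $p^2+p-1$, and the cocycle identity for $C_p$ gives
\begin{equation}\label{eqn:Theta}
d\theta=v_1^{p-1}b,\qquad\text{where } b=C_p(t|1,1|t)\equiv b_{11}\bmod v_1^{p-1}.
\end{equation}
So $\theta$ defines a class in $H^1(R_\ell)$. Let $g'\in H^{s+2}(R_\infty)$ be the image of $\theta g$ under the connecting homomorphism. It has residue $m-1$. By Lemma~\ref{lem:Small}, $v_1^2\theta$ is a permanent cycle, and hence so is $v_1^2g'$.

Lift $g$ to a mod $p$ cochain $\tilde g$, and write $d\tilde g=v_1^\ell r$. Then $g'$ is represented by
\[
v_1^{p-1-\ell}\,b\tilde g-\theta r.
\]
The cocycle $r$ has residue $m$, so it is a coboundary in $\Omega_{L-1}/v_1^m$, by Proposition~\ref{prop:Gap}. In that complex $\theta$ is a cocycle of size zero, so $\theta r$ is a coboundary too. The first term depends only on $b\tilde g$ modulo $v_1^{e+2}$, where it represents $b_{11}g$. Therefore $\sigma(g')=\sigma(b_{11}g)$.

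By Lemma~\ref{lem:Small}, $v_1^2h_{12}\in H^1(R_\infty)$ is a permanent cycle. Let $G\in H^{s+4}(BP_*)$ be the image of $v_1^2h_{12}\cdot v_1^2g'$ under the connecting homomorphism for multiplication by $p$. This is a permanent cycle for the sphere, in the stem $2N'$. The mod $p$ Bockstein is a derivation which sends $h_{12}$ to $-b_{11}$. So the reduction of $G$ is $-v_1^4b_{11}g'$ plus a multiple of $h_{12}$, and $h_{12}$ maps to zero in $\Omega$.

The reductions of $G$ and $h_{10}G$ have residues $m+4$ and $m+5$, and they are in range. Their symbols are unit multiples of
\[
b_{20}^{s/2+2}\qquad\text{and}\qquad h_{21}b_{20}^{s/2+2}.
\]
So both are non-zero permanent cycles. They have filtration at most $s+5<2p-1$, so no differential can hit them.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:Local}}
Regard the $f_i$ as polynomials in an indeterminate $p$. The last row of Table~\ref{Tab:Gen} shows that $1$ lies in the integral span of $f_1,\dots,f_5$. The rows for $f_1$, $f_2$, $f_4$, and $f_3$ then give $p$, $p^3$, $p^2$, and $p^4$ in turn. So the $f_i$ are a basis for the integer polynomials of degree at most $4$.

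Put $\epsilon=2^{-18}$. Let $\mathcal U$ be the set of coefficient vectors of the real polynomials
\[
-\epsilon f_1+\sum_{i=1}^5\mu_if_i,\qquad\epsilon/4000<\mu_i<\epsilon/2000.
\]
This set is open and independent of the prime, and the leading coefficient $\mu_3+2\mu_5$ is positive.

Suppose that $p$ is large and admissible for $N$. Expanding in the basis $f_i$, we can write each of $N$ and $N-(p-1)$ in the form $f_0-\ell f_1+\sum m_if_i$, with integers $m_i=\mu_ip+O(1)$. These lie in $[0,L/100]$, since $L/100=\epsilon p/1000+O(1)$. Proposition~\ref{prop:Family} applied to $N'=N$ gives the stem $2N$, and applied to $N'=N-(p-1)$ it gives the stem $2N-1$. \qed

\section{Relationship with $EO_{p-1}$}\label{sec:EO}
By the computation of Hopkins and Miller, the part of $\pi_*EO_{p-1}$ in positive filtration lies in $O(p^2)$ congruence classes modulo $2p^2(p-1)^2$ \cite{Nave,CHO}. The resulting densities are summable over $p$, and so the large primes reach only a small proportion of the stems in this way. The family above occupies a proportion of the stems below $p^5$ which is bounded away from zero independently of $p$. That is the property Lemma~\ref{lem:Digits} needs.

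Two features of Hill's computation have direct counterparts here. His Bockstein differential $d_{p-1}(x_{p-1})\doteq a_{p-2}^{p-1}b$ has the same form as (\ref{eqn:Theta}). It cuts off a tower at length $p-1$, and we use that truncation to return from $M_\ell$ to $V(0)$. His differential on the discriminant comes from Toda's relation for $\beta_1$, which is detected by $b_{10}$. Proposition~\ref{prop:Toda} applies the same relation to $b_{20}$.

Parts of the family have appeared before. In weights below $p^3$, the products of $v_1$, $v_2^p$, and $b_{11}$ lie in the range of Ravenel's calculations \cite[Chapter 7]{GreenBook}. Differentials which hit multiples of $b_{i0}^p$ are central to the work of Mahowald, Ravenel, and Shick on the telescope conjecture \cite{MRS}. The additional ingredients here are the symbol, which detects products in weights up to a constant times $p^4$, and the class $g_5$. Without $g_5$, the degrees in Table~\ref{Tab:Gen} span a lattice of rank four, and the family fills only a proportion of about $1/p$ of the stems.

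\begin{thebibliography}{99}

\bibitem{BHHM} M.~Behrens, M.~Hill, M.~J. Hopkins, and M.~Mahowald, \emph{Detecting exotic spheres in low dimensions using coker $J$}, J. Lond. Math. Soc. \textbf{101} (2020), 1173--1218.

\bibitem{BBQ} P.~Bhattacharya, I.~Bobkova, and J.~D. Quigley, \emph{New infinite families in the stable homotopy groups of spheres}, preprint, 2024.

\bibitem{Browder} W.~Browder, \emph{The Kervaire invariant of framed manifolds and its generalization}, Ann. of Math. \textbf{90} (1969), 157--186.

\bibitem{Burklund} R.~Burklund, \emph{How big are the stable homotopy groups of spheres?}, with an appendix joint with A.~Senger, arXiv:2203.00670.

\bibitem{BHS} R.~Burklund, J.~Hahn, and A.~Senger, \emph{On the boundaries of highly connected, almost closed manifolds}, Acta Math. \textbf{231} (2023), 205--344.

\bibitem{CD} C.~Carrick and J.~M. Davies, \emph{Nonvanishing of products in $v_2$-periodic families at the prime $3$}, preprint, 2024.

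\bibitem{CHO} H.~Chatham, Y.~Hu, and M.~Opie, \emph{High-corank torsion in homotopy of unitary groups via topological modular forms and higher real $K$-theories}, arXiv:2608.19411.

\bibitem{CLM} F.~R. Cohen, T.~J. Lada, and J.~P. May, \emph{The homology of iterated loop spaces}, Lecture Notes in Math., vol. 533, Springer, 1976.

\bibitem{GR} A.~Granville and O.~Ramar\'e, \emph{Explicit bounds on exponential sums and the scarcity of squarefree binomial coefficients}, Mathematika \textbf{43} (1996), 73--107.

\bibitem{Hill} M.~A. Hill, \emph{The $5$-local homotopy of $eo_4$}, Algebr. Geom. Topol. \textbf{8} (2008), 1741--1761.

\bibitem{HHR} M.~A. Hill, M.~J. Hopkins, and D.~C. Ravenel, \emph{On the nonexistence of elements of Kervaire invariant one}, Ann. of Math. \textbf{184} (2016), 1--262.

\bibitem{Hovey} M.~Hovey, \emph{Homotopy theory of comodules over a Hopf algebroid}, Contemp. Math. \textbf{346} (2004), 261--304.

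\bibitem{KM} M.~A. Kervaire and J.~W. Milnor, \emph{Groups of homotopy spheres: I}, Ann. of Math. \textbf{77} (1963), 504--537.

\bibitem{MRS} M.~Mahowald, D.~Ravenel, and P.~Shick, \emph{The triple loop space approach to the telescope conjecture}, Contemp. Math. \textbf{271} (2001), 217--284.

\bibitem{MS} K.~Matom\"aki and X.~Shao, \emph{Discorrelation between primes in short intervals and polynomial phases}, Int. Math. Res. Not. (2021), no.~16, 12330--12355.

\bibitem{MRW} H.~R. Miller, D.~C. Ravenel, and W.~S. Wilson, \emph{Periodic phenomena in the Adams-Novikov spectral sequence}, Ann. of Math. \textbf{106} (1977), 469--516.

\bibitem{Nave} L.~S. Nave, \emph{The Smith-Toda complex $V((p+1)/2)$ does not exist}, Ann. of Math. \textbf{171} (2010), 491--509.

\bibitem{Pstragowski} P.~Pstr\k{a}gowski, \emph{Synthetic spectra and the cellular motivic category}, Invent. Math. \textbf{232} (2023), 553--681.

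\bibitem{GreenBook} D.~C. Ravenel, \emph{Complex cobordism and stable homotopy groups of spheres}, second ed., AMS Chelsea, 2004.

\bibitem{Toda} H.~Toda, \emph{Extended $p$-th powers of complexes and applications to homotopy theory}, Proc. Japan Acad. \textbf{44} (1968), 198--203.

\bibitem{WangXu} G.~Wang and Z.~Xu, \emph{The triviality of the $61$-stem in the stable homotopy groups of spheres}, Ann. of Math. \textbf{186} (2017), 501--580.

\end{thebibliography}

\end{document}
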